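\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title{Global existence and uniqueness for the Vlasov--Poisson system with attractive point charges in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a collisionless gas in $\R^3$ which is attracted by finitely many moving point charges or point masses. The initial distribution is bounded, integrable and of any size, and the one-particle energy is bounded on its support. We prove that there is exactly one solution with the same properties, and that it exists as long as the points stay apart. In particular it is global for one point, and for any number of mutually repelling points. To our knowledge, such a result was previously known only for points which repel the gas.
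\end{abstract}

\section{Introduction}

Electrons moving around a few ions and stars moving around a black hole are two basic examples of a continuous medium interacting with concentrated bodies. In both cases the medium is described by the Vlasov--Poisson equation and the bodies by Newton's law. In both cases the bodies attract the medium.

Without point bodies the Cauchy problem in $\R^3$ is well understood. Global solutions for large data were constructed by Pfaffelmoser \cite{Pf}, Schaeffer \cite{Sc} and Lions and Perthame \cite{LP}. Loeper \cite{Lo} proved uniqueness when the spatial density is bounded. The coupling with point charges, known as the plasma-charge model, was studied in the plane by Caprino and Marchioro \cite{CM}. In three dimensions Marchioro, Miot and Pulvirenti \cite{MMP} proved global existence and uniqueness for \emph{repulsive} charges and a bounded, compactly supported plasma which is initially separated from them. For a repulsive charge, existence without this separation is treated in \cite{DMS}, and the asymptotic behaviour of small solutions in \cite{PWY}.

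Much less is known when the interaction is \emph{attractive}. Caprino, Marchioro, Miot and Pulvirenti \cite{CMMP} proved global existence in the plane, without uniqueness. Global weak solutions in three dimensions are constructed in \cite{CZW}, again without uniqueness. Kepka and Widmayer \cite{KW} obtained unique global solutions for small, radially symmetric data concentrated on hyperbolic orbits. As far as we know, the attractive counterpart of the theorem of \cite{MMP} has remained open, even locally in time.

The difficulty is that a bound on the energy of a particle no longer keeps it away from a charge. Particles pass arbitrarily close at arbitrarily high speed, and the natural bound on the density at distance $r$ is $r^{-1/2}$. Moreover, two solutions have their singular forces at different points. The last obstruction is familiar from the vortex-wave system. There it is avoided in \cite{LM,Me} by assuming that the vorticity is constant, or very nearly so, near the vortex.

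In this paper we prove the attractive counterpart of \cite{MMP}, for both the electrostatic and the gravitational model. Uniqueness is Theorem \ref{T:uniq} and global existence is Theorem \ref{T:exist}. No smallness or symmetry is assumed.

Our starting point is the method of Chemetov, Ne\v casov\'a and Muha \cite{CNM} for a rigid body in a viscous fluid (see also \cite{GS,IW}). They move one solution to the geometry of the other by a map which is rigid near the body, and they control the resulting errors by the difference of the two rigid motions. For a point body this map is a translation. It makes the two singular forces identical, and the price is the difference of the accelerations of the point. We estimate that difference in a time-integrated form by a local balance of momentum. The velocity field of such a map also defines the one-particle energy in the existence proof.

We use several other known ideas. Bounding the one-particle energy on the support is the strategy of \cite{CM,MMP}, and the separate treatment of slow particles goes back to \cite{Pf,Sc}. For the fast particles we use a Morawetz multiplier, known in kinetic theory from \cite{LP2,Pe}, which we centre on a moving particle. The use of Kepler integrals as variables is classical in celestial mechanics \cite{SS} and is also central in \cite{PWY,KW}.

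\section{Preliminaries}

Let $f(t,X,V)\ge0$ be the distribution of the gas in $\R^3\times\R^3$. Let $\xi_1(t),\dots,\xi_N(t)$ be the positions of the point bodies, which we call \emph{centres}. Put $K(x)=\nabla|x|^{-1}=-x/|x|^3$. We consider the system
\begin{gather}
\partial_tf+V\cdot\nabla_Xf+\Big(E+\sum_j\kappa_jK(X-\xi_j)\Big)\cdot\nabla_Vf=0,\label{V}\\
E=\gamma K*\rho,\qquad \rho=\int f\,dV,\label{P}\\
m_j\xi_j''=\kappa_j(K*\rho)(\xi_j)+\sum_{k\ne j}c_{jk}K(\xi_j-\xi_k),\label{N}
\end{gather}
with $f$, $\xi_j$, $\xi_j'$ given at $t=0$. Here $\kappa_j,m_j>0$, while $\gamma$ and $c_{jk}=c_{kj}$ are real. Electrons and ions correspond to $\gamma=-1$, $c_{jk}=-\kappa_j\kappa_k$. Gravitation corresponds to $\gamma=1$, $\kappa_j=m_j$, $c_{jk}=m_jm_k$. We write
\[
r(t,X)=\min\{1,|X-\xi_1|,\dots,|X-\xi_N|\},\qquad
h_j=\frac12|V-\xi_j'|^2-\frac{\kappa_j}{|X-\xi_j|}.
\]

\begin{definition}\label{D}
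A state $(f,\xi,\xi')$ is $H$-admissible if $0\le f\in L^1\cap L^\infty$, the centres are distinct, and $|h_j|\le H$ for almost every $(X,V)$ with $f(X,V)>0$, where $\xi_j$ is the centre nearest to $X$. A pair $(f,\xi)$ is a solution on $[0,T]$ if:

1) $f\in L^\infty(0,T;L^1\cap L^\infty)$ is narrowly continuous in time, $\xi_j\in W^{2,\infty}(0,T)$, and there is $H$ such that the state is $H$-admissible at every $t\in[0,T]$;

2) \eqref{V}--\eqref{P} hold in the sense of distributions on $(0,T)\times\R^6$, and \eqref{N} holds almost everywhere.
\end{definition}

Every bounded $f_0\ge0$ with compact support separated from the centres is admissible. These are the data of \cite{MMP}. An admissible gas may also touch the centres. The definition excludes distributions which occupy arbitrarily tightly bound orbits, and we make no claim about them.

We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for a two-sided bound. In this section and the next, constants depend on the parameters of the system, on $H$, on the norms in 1), and on the least distance between the centres on $[0,T]$.

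For $a\ge0$ and $q\geq1$ the shell $\{W\in\R^3:\ |\frac12|W|^2-a|\le q^2\}$ has volume at most $C(q^3+q^2a^{1/2})$. Hence every solution satisfies
\begin{equation}\label{cusp}
|V|\lesssim r^{-1/2}\ \text{ where } f>0,\qquad \rho\lesssim r^{-1/2}.
\end{equation}
Since $r^{-1/2}|X-Y|^{-2}\le r^{-5/2}+|X-Y|^{-5/2}$, we also have
\begin{equation}\label{ball}
\int_{|X-Y|\le s}\frac{r(X)^{-1/2}}{|X-Y|^2}\,dX\lesssim s^{1/2},\qquad Y\in\R^3,\quad 0<s\le1.
\end{equation}
Thus $K*\rho$ is an absolutely convergent integral and is bounded. All terms in the equations therefore make sense.

We recall the superposition principle \cite[Theorem 8.2.1]{AGS}.

\begin{theorem}\label{T:sup}
Let $\mu_t$, $t\in[0,T]$, be a narrowly continuous family of probability measures on $\R^n$ solving $\partial_t\mu_t+\operatorname{div}(b\mu_t)=0$. Suppose that $b$ is a Borel field with $\int_0^T\!\int|b|^p\,d\mu_t\,dt<\infty$ for some $p>1$. Then the $\mu_t$ are the time marginals of a probability measure concentrated on absolutely continuous integral curves of $b$.
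\end{theorem}

We close the section with two properties of solutions. Put $\mu=f_0\,dX\,dV$. Initial points $a\in\R^6$ will be called \emph{labels}.

\begin{lemma}\label{L:basic}
Let $(f,\xi)$ be a solution on $[0,T]$.

(i) For $\mu$-almost every $a$ there is a unique characteristic $(X_a,V_a)$ of \eqref{V} on $[0,T]$ which starts at $a$ and avoids the centres. The image of $\mu$ under $a\mapsto(X_a(t),V_a(t))$ is $f(t)$. With $r_a(t)=r(t,X_a(t))$, we have $|(r_a^{3/2})'|\lesssim1$.

(ii) The function $\Xi_j(t)=(K*\rho)(t,\xi_j(t))$ satisfies
\[
|(K*\rho)(t,X)-\Xi_j(t)|\lesssim|X-\xi_j(t)|^{1/2},\qquad |\Xi_j(t)-\Xi_j(t')|\lesssim|t-t'|^{1/3}.
\]
\end{lemma}

\begin{proof}
(i) Where $f>0$, the phase space field of \eqref{V} is $O(r^{-2})$. By \eqref{cusp} it belongs to $L^p(f)$ for $p<5/4$. So mass is conserved, and Theorem \ref{T:sup} applies after normalization. Almost every curve satisfies the energy bound of Definition \ref{D} at all rational times. Its velocity is continuous, hence bounded, so the curve stays at a positive distance from the centres. Away from the centres $\rho$ is locally bounded and the force is locally log-Lipschitz. By Osgood's criterion the curve is determined by its initial point. Finally, $|r_a'|\lesssim1+|V_a|\lesssim r_a^{-1/2}$.

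(ii) It suffices to consider small $s=|X-\xi_j|$. By \eqref{ball}, sources within distance $2s$ of $\xi_j$ contribute $O(s^{1/2})$. The others contribute at most
\[
Cs\int_{|Y-\xi_j|>2s}\rho(Y)|Y-\xi_j|^{-3}\,dY\lesssim s^{1/2}.
\]
For the second bound let $|t-t'|$ be small, and put $s=C_0|t-t'|^{2/3}$ with $C_0$ large. By (i), labels with $r_a(t)\le s$ satisfy $r_a\le2s$ between $t$ and $t'$. They contribute $O(s^{1/2})$ to $\Xi_j$ at both times. The other labels satisfy $r_a\ge s/2$. Their contribution changes at a rate at most $C\int_{r\ge s/2}\rho\,r^{-7/2}\,dX\lesssim s^{-1}$.
\end{proof}

\section{Uniqueness}

Let $(f,\xi)$ and $(\tilde f,\tilde\xi)$ be two solutions on $[0,T]$ with the same initial state. For any quantity $q$ we write $\delta q=q-\tilde q$. After discarding a null set, Lemma \ref{L:basic} applies to every label in both solutions.

\begin{theorem}\label{T:uniq}
The two solutions coincide on $[0,T]$.
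\end{theorem}

The proof consists of Lemmas \ref{L:disp}--\ref{L:main}. We first describe how the solutions are compared.

Fix $r_1>0$, small compared with $1$ and with the distances between the centres. Let $\cI_j$ be the set of labels with $|X_a(0)-\xi_j(0)|\le r_1$. We call these labels \emph{inner} and all others \emph{outer}. By Lemma \ref{L:basic}(i) there is $T_1>0$ such that on $[0,T_1]$, in both solutions, inner particles stay within $2r_1$ of their centre and outer particles satisfy $r\ge r_1/2$.

Near the $j$-th centre we translate the second solution by $\xi_j-\tilde\xi_j$. This amounts to comparing, for $a\in\cI_j$,
\[
(x,v)=(X_a-\xi_j,\,V_a-\xi_j')\quad\text{with}\quad(\tilde x,\tilde v)=(\tilde X_a-\tilde\xi_j,\,\tilde V_a-\tilde\xi_j').
\]
Both pairs solve an equation with the same singular part:
\begin{equation}\label{rel}
x''=\kappa_jK(x)+F,\qquad F=G-\xi_j'',\qquad G=E(X_a)+\sum_{k\ne j}\kappa_kK(X_a-\xi_k).
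\end{equation}
Here $|F|,|\tilde F|\le C_1$, with $C_1$ independent of $r_1$. For small $r_1$ the Appendix applies. It associates with $(x,v)$ the energy $h$, the angular momentum $\ell$, the Runge--Lenz vector $A$ and the pericentre time $\tau$.

For any label put $r_+=\max(r,\tilde r)$ and $r_-=\min(r,\tilde r)$. For an inner label Lemma \ref{A:time} gives $|\{t:r_-\le s\}|\lesssim s^{3/2}$. Summing over dyadic values of $r_-$, we obtain for $L\ge1$
\begin{equation}\label{times}
\int\frac{dt}{r_-}\lesssim1,\qquad
\int_{r_->e^{-2L}}\frac{dt}{r_-^{3/2}}\lesssim L,\qquad
\int_{r_-\le e^{-2L}}\frac{dt}{r_-^{1/2}}\lesssim e^{-2L}.
\end{equation}

We use two parameters. First $\Lambda\ge1$ will be fixed, and then $L\ge L_0(\Lambda)$ will tend to infinity. Constants do not depend on $\Lambda$, on $L$, or on the label. Set
\[
\lambda=\Lambda L,\qquad T_0=\min\Big(T_1,\frac1{2\Lambda}\Big),\qquad \alpha(t)=e^{\lambda t-L},\qquad B(s)=1+\frac1{\lambda s}.
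\]
Thus $e^{-L}\le\alpha\le e^{-L/2}$ on $[0,T_0]$. With $w=r_+^{3/2}+\lambda^{-1}$, define
\[
d_a=\begin{cases}|\delta\ell|+|\delta A|+r_+^{3/2}|\delta h|+|\delta\tau|/w,&a\text{ inner},\\
|\delta X_a|+|\delta V_a|,&a\text{ outer}.\end{cases}
\]
Let $D(t)$ be the supremum of all $d_a(t)$ and all $|\delta\xi_j(t)|+|\delta\xi_j'(t)|$. Then $D(0)=0$. Moreover $D$ is continuous: $\ell,A,\tau,r_+^{3/2}$ and the outer trajectories are uniformly Lipschitz, and $h'$ is uniformly bounded in $L^2$ by \eqref{times}. In the next four lemmas we assume that, for some $t_*\le T_0$,
\begin{equation}\label{boot}
D(t)\le\alpha(t)\qquad\text{on }[0,t_*].
\end{equation}

A \emph{window} is a subinterval of $[0,t_*]$ of length at most $1/\lambda$. Since $|w'|\lesssim1$ and $w\ge1/\lambda$, both $\alpha$ and $w$ vary by a bounded factor on a window. Split $[0,t]$ backwards from $t$ into windows $J_0,J_1,\dots$, all but the last of length $1/\lambda$. On $J_n$ we have $\alpha\le e^{-n}\alpha(t)$ and $(w/w(t))^{\pm1}\lesssim1+n$. Hence
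\begin{equation}\label{sum}
\sum_n\sup_{J_n}\alpha w^k\lesssim\alpha(t)w(t)^k,\qquad k=-1,0,1.
\end{equation}

\begin{lemma}\label{L:disp}
For an inner label the quantity $\Delta$ of Lemma \ref{A:diff} satisfies $\Delta\lesssim\alpha B(r_+)$, and
\begin{equation}\label{dxdv}
|\delta x|\le C_2\,\alpha\,r_+^{1/2}B(r_+),\qquad|\delta v|\lesssim\frac{\alpha B(r_+)}{(r\tilde r)^{1/2}},
\end{equation}
with $C_2$ independent of $r_1$. Moreover, with $\beta(s)=s^{1/2}B(s)$,
\begin{equation}\label{dx2}
|\delta x|\lesssim\alpha\min\{\beta(r),\beta(\tilde r)\},\qquad w\lesssim r_-^{3/2}+\lambda^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{boot}, $\Delta\lesssim\alpha(1+w/r_+)\le2\alpha B(r_+)$. So \eqref{dxdv} follows from Lemma \ref{A:diff}.

If $r_+\ge1/\lambda$, then $|\delta x|\lesssim e^{-L/2}\lambda^{1/2}r_+$. For large $L$ this gives $r_-\ge r_+/2$, and \eqref{dx2} follows. If $r_+<1/\lambda$, then \eqref{dx2} holds because $\beta$ decreases on $(0,1/\lambda]$ and $w\le2/\lambda$.
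\end{proof}

We now fix $r_1$ so small that, in addition, $4C_1C_2r_1\le1/4$. The next two lemmas estimate the two parts of $\delta F$.

\begin{lemma}\label{L:field}
For every label, $|E(X_a)-\tilde E(\tilde X_a)|\lesssim L\alpha B(r_-)$. For an inner label,
\[
|\delta G|\lesssim\min\{1,L\alpha B(r_-)\}.
\]
\end{lemma}

\begin{proof}
Put $z=X_a-X_b$ and $\tilde z=\tilde X_a-\tilde X_b$. We have to bound $\int|K(z)-K(\tilde z)|\,d\mu(b)$.

If $a$ and $b$ are inner labels of different centres, then $|z|,|\tilde z|\gtrsim1$. By \eqref{dx2} these $b$ contribute at most $C\alpha(1+\beta(r_a))\lesssim\alpha B(r_a)$.

For all other $b$,
\begin{equation}\label{dz}
|z-\tilde z|\lesssim\alpha\big(\beta(r_a)+\beta(r_b)\big),
\end{equation}
and the same holds with $\tilde r_a,\tilde r_b$. Indeed, if $a,b\in\cI_j$, then $z-\tilde z=\delta x_a-\delta x_b$ does not contain $\delta\xi_j$. If one of the labels is outer, the right side is at least $c\alpha$, which covers $\delta\xi$.

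By \eqref{ball}, the labels with $\min(|z|,|\tilde z|)\le e^{-2L}$ contribute $O(e^{-L})$. For the rest we use
\[
|K(z)-K(\tilde z)|\lesssim|z-\tilde z|\big(|z|^{-3}+|\tilde z|^{-3}\big).
\]
By symmetry it suffices to treat the term with $|z|^{-3}$. The region $|z|\ge1$ gives $O(\alpha B(r_a))$. For $0\le k\le1$ we have
\[
\int_{e^{-2L}<|X-X_a|<1}\frac{r(X)^{-k}}{|X-X_a|^3}\,dX\lesssim L\,r_a^{-k}.
\]
This is clear for the part where $r(X)\ge r_a/2$. On the other part $|X-X_a|\ge r_a/2$, and the integral of $r^{-k}$ is $O(r_a^{3-k})$. Since $\rho\lesssim r^{-1/2}$ and $\rho\beta(r)\lesssim B(r)$, inequality \eqref{dz} gives the bound
\[
CL\alpha\big(\beta(r_a)r_a^{-1/2}+B(r_a)\big)\lesssim L\alpha B(r_a).
\]

The remaining terms of $\delta G$ are $O(\alpha+|\delta x|)$, and $G,\tilde G$ are bounded.
\end{proof}

\begin{lemma}\label{L:recoil}
For $t,t'$ in a window,
\[
|\delta\xi_j'(t)-\delta\xi_j'(t')|\lesssim\alpha\big(L|t-t'|+\lambda^{-1}|t-t'|^{1/3}\big)\lesssim\alpha/\Lambda.
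\]
\end{lemma}

\begin{proof}
Let $s=C_0|t-t'|^{2/3}$ with $C_0$ large, and let $\cN$ be the set of $b\in\cI_j$ with $r_-(t)\le s$. Between $t$ and $t'$ we have $r_-\le2s$ on $\cN$ and $r_-\ge s/2$ on $\cI_j\setminus\cN$. For $b\in\cN$ we insert $\kappa_jK(x_b)=v_b'-G_b+\xi_j''$ in \eqref{N}. This gives the momentum balance
\begin{equation}\label{mom}
\big(m_j+\mu(\cN)\big)\xi_j''+\frac d{dt}\int_\cN v_b\,d\mu
=\int_\cN G_b\,d\mu-\kappa_j\int_{\cI_j\setminus\cN}K(x_b)\,d\mu+\mathcal R_j,
\end{equation}
where $\mathcal R_j$ is the force of the other centres and of the labels outside $\cI_j$. The second solution satisfies the same identity with the same set $\cN$.

We subtract the two identities. A nonnegative function of $r_-$ is at most the sum of its values at $r$ and at $\tilde r$. So \eqref{cusp} for both solutions, together with Lemmas \ref{L:disp} and \ref{L:field}, gives
\begin{align*}
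\int_\cN|\delta v_b|\,d\mu&\lesssim\alpha\int_{|x|\le2s}\frac{B(|x|)}{|x|^{3/2}}\,dx\lesssim\alpha\Big(s^{3/2}+\frac{s^{1/2}}\lambda\Big),\\
\int_{\cI_j\setminus\cN}|K(x_b)-K(\tilde x_b)|\,d\mu&\lesssim\alpha\int_{s/2\le|x|\le1}\frac{B(|x|)}{|x|^3}\,dx\lesssim\alpha\Big(L+\frac1{\lambda s}\Big),\\
\int_\cN|\delta G_b|\,d\mu+|\delta\mathcal R_j|&\lesssim L\alpha.
\end{align*}
In the second line we used $\log(1/s)\le\log\lambda+1/(\lambda s)$. Integration from $t'$ to $t$ proves the lemma.
\end{proof}

We come to the principal lemma of this section.

\begin{lemma}\label{L:main}
If $\Lambda$ is large enough and $L\ge L_0(\Lambda)$, then \eqref{boot} implies $D\le\alpha/2$ on $[0,t_*]$.
\end{lemma}

\begin{proof}
\emph{Centres and outer labels.} Lemma \ref{L:recoil} and \eqref{sum} give $|\delta\xi_j|+|\delta\xi_j'|\lesssim\alpha/\Lambda$. For an outer label Lemma \ref{L:field} gives $|d_a'|\lesssim L\alpha$, so $d_a\lesssim\alpha/\Lambda$. From now on let $a\in\cI_j$.

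\emph{The variables $A,\ell,\tau$.} By \eqref{var}, each of them solves $Z'=\Psi F$, where $\Psi$ has order $n=1,2,4$ respectively. We write
\[
\delta Z'=(\delta\Psi)\tilde F+\Psi\,\delta G-\Psi\,\delta\xi_j''.
\]
By Lemmas \ref{A:diff}, \ref{L:disp} and \ref{L:field}, the first two terms are $O\big(r_+^{(n-1)/2}L\alpha B(r_-)\big)$. On a window $J$ we have $\int_JB(r_-)\,dt\lesssim1/\lambda$ by \eqref{times}. We integrate the last term by parts. Its integral is at most
\[
\Big(2\sup_J|\Psi|+\int_J|\Psi'|\,dt\Big)\operatorname{osc}_J\delta\xi_j',
\]
which is controlled by Lemmas \ref{A:time} and \ref{L:recoil}. Hence the increment of $\delta Z$ on $J$ is at most $C\Lambda^{-1}\sup_J\alpha\,r_+^{(n-1)/2}$. For $n=4$ we have $r_+^{3/2}\le w$. Summing by \eqref{sum}, we obtain
\begin{equation}\label{three}
|\delta A|+|\delta\ell|+|\delta\tau|/w\lesssim\alpha/\Lambda.
\end{equation}

\emph{The energy.} We have
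\begin{equation}\label{dh}
\delta h'=\delta v\cdot\tilde F+v\cdot\delta G-v\cdot\delta\xi_j''.
\end{equation}
We shall compare all three terms with $Q=r_-^{-1/2}\min\{1,L\alpha B(r_-)\}$. By \eqref{dx2},
\[
wQ\lesssim L\alpha\,\big(r_-^{3/2}+\lambda^{-1}\big)\,r_-^{-1/2}B(r_-)\lesssim L\alpha\big(1+\lambda^{-2}r_-^{-3/2}\big).
\]
We use this where $r_->e^{-2L}$, and $wQ\lesssim r_-^{-1/2}$ elsewhere. By \eqref{times}, on every window
\begin{equation}\label{Q}
\int_JwQ\,dt\lesssim\alpha\Big(\frac L\lambda+\frac{L^2}{\lambda^2}\Big)+e^{-2L}\lesssim\frac\alpha\Lambda.
\end{equation}

The second term of \eqref{dh} is $O(Q)$ by Lemma \ref{L:field}.

For the third term, let $t_0$ minimize $r$ on the window $J$ and put $g(t)=\delta\xi_j'(t)-\delta\xi_j'(t_0)$. Lemma \ref{A:time} gives $|t-t_0|\lesssim r(t)^{3/2}$. By Lemma \ref{L:recoil} and the boundedness of $\xi_j'',\tilde\xi_j''$,
\[
|g|\lesssim\alpha/\Lambda,\qquad|g|\lesssim r^{3/2}\min\{1,L\alpha B(r)\}.
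\]
We integrate $v\cdot g'$ by parts on $J$. Since $|v'|\lesssim r^{-2}$, we have $|v'||g|\lesssim Q$. At the endpoints,
\[
w|v||g|\lesssim(r+\lambda^{-1}r^{-1/2})|g|\lesssim\alpha/\Lambda+\lambda^{-1}L\alpha\,rB(r)\lesssim\alpha/\Lambda.
\]
Thus $|\int_Jv\cdot\delta\xi_j''\,dt|\lesssim\alpha/(\Lambda w)$.

We treat the first term on the whole of $[0,t]$. Let $t_1$ minimize $\tilde r$ on this interval. By Lemma \ref{L:basic}(ii) and \eqref{N}, $\tilde F$ differs by $O(\tilde r^{1/2})$ from a function of time which is bounded in $C^{1/3}$. Since $|s-t_1|\lesssim\tilde r(s)^{3/2}$, it follows that
\[
|\tilde F(s)-\tilde F(t_1)|\lesssim\tilde r(s)^{1/2},\qquad 0\le s\le t.
\]
Together with \eqref{dxdv} and $|\delta v|\lesssim r_-^{-1/2}$, this gives $|\delta v|\,|\tilde F-\tilde F(t_1)|\lesssim Q$. What remains is $\int_0^t\delta v\cdot\tilde F(t_1)\,ds=\delta x(t)\cdot\tilde F(t_1)$.

Adding the three terms and using \eqref{Q} and \eqref{sum}, we find
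\[
|\delta h(t)|\le C_1|\delta x(t)|+\frac{C\alpha(t)}{\Lambda w(t)}.
\]
By \eqref{dxdv} and the choice of $r_1$,
\[
C_1r_+^{3/2}|\delta x|\le C_1C_2\,\alpha\,(r_+^2+r_+/\lambda)\le\alpha/4.
\]
With \eqref{three} this gives $d_a\le(1/4+C/\Lambda)\alpha$. It remains to take $\Lambda$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:uniq}]
By Lemma \ref{L:main} and the continuity of $D$, inequality \eqref{boot} holds on all of $[0,T_0]$. Letting $L\to\infty$ in \eqref{boot} and \eqref{dx2}, we see that the centres and almost all characteristics coincide on $[0,T_0]$. Hence $f=\tilde f$ there. The step $T_0$ depends only on bounds valid on $[0,T]$, so finitely many steps cover $[0,T]$.
\end{proof}

\section{Global existence}

\begin{theorem}\label{T:exist}
Let the initial state be $H_0$-admissible for some $H_0$. Then there are $T_*\in(0,\infty]$ and a pair $(f,\xi)$ which is a solution of \eqref{V}--\eqref{N} on $[0,T]$ for every $T<T_*$. If $T_*<\infty$, then
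\[
\liminf_{t\to T_*}\ \min_{j\ne k}|\xi_j(t)-\xi_k(t)|=0.
\]
If $N=1$, or if $c_{jk}<0$ for all $j\ne k$, then $T_*=\infty$. In these cases the state at time $t$ is $H(t)$-admissible with $H(t)\le\exp(Ce^{Ct})$.
\end{theorem}

We replace $K$ everywhere in \eqref{V}--\eqref{N} by $K_\varepsilon=\nabla\Phi_\varepsilon$, where $\Phi_\varepsilon=(|x|^2+\varepsilon^2)^{-1/2}$ and $0<\varepsilon<1$. Note that
\[
\Phi_\varepsilon\le|x|^{-1},\qquad|K_\varepsilon|\le|x|^{-2},\qquad x\cdot K_\varepsilon\ge-\Phi_\varepsilon.
\]
We also restrict $f_0$ to the set $\{r\ge\varepsilon^{1/2}\}$. On this set each $\Phi_\varepsilon(X-\xi_j)$ differs from $|X-\xi_j|^{-1}$ by at most $1$.

The new kernel is smooth, and it is bounded together with its derivatives. By the usual contraction argument \cite{Do}, the regularized system has a global solution, transported by a volume preserving flow. It conserves the energy
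\[
\frac12\int|V|^2f+\frac12\sum_jm_j|\xi_j'|^2-\frac\gamma2\int\rho\,\Phi_\varepsilon*\rho-\sum_j\kappa_j(\Phi_\varepsilon*\rho)(\xi_j)-\sum_{j<k}c_{jk}\Phi_\varepsilon(\xi_j-\xi_k).
\]
We call a characteristic \emph{occupied} if it starts at a point where the restricted $f_0$ is positive and the bound of Definition \ref{D} holds.

Lemmas \ref{L:energy}--\ref{L:growth} concern the regularized solution, on a time interval starting at $0$ on which
\begin{equation}\label{sep}
|\xi_j-\xi_k|\ge d\quad\text{for }j\ne k,\qquad0<d\le1.
\end{equation}
Constants now depend only on the initial state, the parameters of the system and $d$.

Let $0\le\chi\le1$ be smooth, equal to $1$ for $|x|\le d/8$ and to $0$ for $|x|\ge d/4$. Put $\chi_j=\chi(X-\xi_j)$. The field $\eta=\sum_j\chi_j\xi_j'$ coincides near each centre with the velocity of that centre. We define
\[
\cH(t,X,V)=\frac12|V-\eta|^2-\sum_j\kappa_j\Phi_\varepsilon(X-\xi_j).
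\]
At $t=0$ this function is bounded on occupied characteristics, uniformly in $\varepsilon$.

\begin{lemma}\label{L:energy}
We have
\begin{equation}\label{en}
\int(|V|^2+|\cH|)f+\|\rho\|_{L^{5/3}}+\sum_j|\xi_j'|\lesssim1,
\end{equation}
and along every characteristic
\begin{equation}\label{dH}
|\cH'|\lesssim(1+|V|)\Big(|E(X)|+\sum_j|\xi_j''|\Big)+1+|\cH|.
\end{equation}
If all $c_{jk}$ are negative, there is $d>0$ such that \eqref{sep} holds for all times and all small $\varepsilon$.
\end{lemma}

\begin{proof}
The initial energy is bounded by \eqref{cusp}. Let $\mathcal K=\int|V|^2f$. Since $f$ is bounded, $\|\rho\|_{5/3}\lesssim\mathcal K^{3/5}$. Also $\|\Phi_\varepsilon*\rho\|_\infty\lesssim\|\rho\|_1+\|\rho\|_{5/3}$. Conservation of energy therefore gives
\[
\frac14\mathcal K+\frac12\sum_jm_j|\xi_j'|^2-\sum_{j<k}c_{jk}\Phi_\varepsilon(\xi_j-\xi_k)\le C,
\]
with $C$ independent of $d$. This proves \eqref{en} and the last assertion. Next,
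\begin{align*}
\cH'={}&(V-\eta)\cdot\Big(E-\sum_j\chi_j\xi_j''\Big)+\sum_j\kappa_jK_\varepsilon(X-\xi_j)\cdot(\xi_j'-\eta)\\
&-\sum_j\big((V-\xi_j')\cdot\nabla\chi_j\big)\,\xi_j'\cdot(V-\eta).
\end{align*}
The second term is bounded, because $\eta=\xi_j'$ near $\xi_j$. The third is supported where $r\ge d/8$, and there $|V|^2\lesssim1+|\cH|$.
\end{proof}

In the next two lemmas $P$ is large and $R=P^{-2}$. We work on a time interval $J$ with $|J|\le1$, on which $|\cH|\le P^2$ along all occupied characteristics. Along them $|V|\lesssim P+r^{-1/2}$.

For $q\ge1$ let $\rho_q$ be the density of the particles with $|\cH|\le q^2$. By the bound on the volume of a shell, $\rho_q\lesssim q^3+q^2r^{-1/2}$. We split at distance $s=q^{-5/3}$ and use \eqref{ball}, \eqref{en} and H\"older's inequality to get
\begin{equation}\label{slow}
\int\frac{\rho_q(X)}{|X-Y|^2}\,dX\lesssim q^3s+q^2s^{1/2}+s^{-4/5}\lesssim q^{4/3}.
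\end{equation}
Define
\[
\cG(t,Y)=P+\int\frac{\rho(t,X)}{|X-Y|^2+R^2}\,dX.
\]
We have $\rho=\rho_P$. The ball $|X-Y|\le R$ contributes $O(P^3R+P^2R^{1/2})=O(P)$ to the integral in \eqref{slow}. Hence
\begin{equation}\label{G}
\int\frac{\rho(X)}{|X-Y|^2}\,dX+|E(Y)|\lesssim\cG(Y)\lesssim P^{4/3},\qquad|\xi_j''|\lesssim\cG(\xi_j).
\end{equation}
The exponent $4/3$ is too large for a global bound. The next lemma improves it on average in time.

\begin{lemma}\label{L:mor}
Let $Y\in C^2(J;\R^3)$ satisfy $|Y'|\lesssim P$ and $\int_J|Y''|\,dt\lesssim P^2$. Then
\[
\int_J\cG(t,Y(t))\,dt\lesssim P^{1/2}+|J|\,P\log P.
\]
\end{lemma}

\begin{proof}
Let $q=P^{3/4}$. Let $\psi$ be a smooth function of $\cH/q^2$ with values in $[0,1]$, equal to $0$ for $|\cH|\le q^2/2$ and to $1$ for $|\cH|\ge q^2$. By \eqref{en}, \eqref{dH} and \eqref{G},
\begin{equation}\label{psi}
\int f\psi\lesssim P^{-3/2},\qquad\Big|\frac{d\psi}{dt}\Big|\lesssim1+|V|\quad\text{along characteristics}.
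\end{equation}
Put $S=(|X-Y|^2+R^2)^{1/2}$ and $W=V-Y'$. Let $W_\perp$ be the part of $W$ orthogonal to $X-Y$. Along a characteristic,
\[
|S'|\le|W|,\qquad S''\ge\frac{|W_\perp|^2}S-|X''|-|Y''|.
\]
The function $M(t)=\int f\psi S'$ is $O(1)$ by \eqref{en} and \eqref{psi}. The error terms in its derivative satisfy
\[
\int f|W|\Big|\frac{d\psi}{dt}\Big|\lesssim P,\qquad
\int f\psi|X''|\lesssim\sum_j\cG(\xi_j),\qquad
\int_J\!\int f\psi|Y''|\lesssim P^{1/2}.
\]
We integrate $M'$ over $J$ and recall that $\cG\ge P$. This gives
\begin{equation}\label{mor}
\int_J\!\int f\psi\frac{|W_\perp|^2}S\lesssim P^{1/2}+\sum_j\int_J\cG(\xi_j)\,dt.
\end{equation}

Now we estimate $\cG(Y)=P+\int fS^{-2}$. The part with weight $1-\psi$ is $O(P)$ by \eqref{slow}. The region $r\le R$ has mass $O(P^{-3})$, so it contributes $O(P^{-3}R^{-2})=O(P)$. The region $S\ge1$ contributes $O(1)$.

In the remaining region $|V|\lesssim P$. Fix $\theta\in(0,1)$. Where $|W_\perp|^2\ge1/(\theta S)$, we have $S^{-2}\le\theta|W_\perp|^2/S$. For given $X$, the other velocities lie in a cylinder of volume $O(P/(\theta S))$. They contribute at most
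\[
C\theta^{-1}P\int_{S\le1}S^{-3}\,dX\lesssim\theta^{-1}P\log P.
\]
Together with \eqref{mor}, this yields
\[
\int_J\cG(Y)\,dt\le C\theta\Big(P^{1/2}+\sum_j\int_J\cG(\xi_j)\,dt\Big)+C\theta^{-1}|J|\,P\log P.
\]
By \eqref{en} and \eqref{G}, we may take $Y=\xi_k$. Summing over $k$ and fixing $\theta$ small proves the lemma for the centres. The same inequality then proves it for every $Y$.
\end{proof}

The lemma cannot be applied directly to a characteristic, whose acceleration near a centre has no uniform bound. However, we only need the characteristics with nearly extremal energy.

\begin{lemma}\label{L:ext}
If an occupied characteristic satisfies $|\cH|\ge P^2/4$ throughout $J$, then
\[
\int_J|\cH'|\,dt\lesssim P^{3/2}+|J|\,P^2\log P.
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} We find a curve $Y$ as in Lemma \ref{L:mor} with $|X-Y|\lesssim R$. If $\cH\le-P^2/4$, then $r\lesssim R$ on $J$. The particle stays near one centre $\xi_j$, and we take $Y=\xi_j$.

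Suppose now that $\cH\ge P^2/4$. Fix $j$ and put $x=X-\xi_j$, $v=V-\xi_j'$ and $R_j=4\kappa_jR$. Where $|x|\le d/8$,
\[
|v|^2\ge P^2/2+2\kappa_j\Phi_\varepsilon(x),\qquad x''=\kappa_jK_\varepsilon(x)+O(P^{4/3}).
\]
There the function $g=x\cdot v/(|x|+R_j)$ satisfies $|g|\lesssim P$ and
\[
g'\ge\frac{R_j|v|^2-\kappa_j(|x|+R_j)\Phi_\varepsilon}{(|x|+R_j)^2}-CP^{4/3}\ge\frac{\kappa_j}{(|x|+R_j)^2}-CP^{4/3}.
\]
We integrate $(\chi(2x)g)'$ over $J$. The term containing the derivative of the cutoff is $O(P^2)$. Hence
\begin{equation}\label{pass}
\int_J\frac{dt}{(|X-\xi_j|+R)^2}\lesssim P^2.
\end{equation}
Let $\zeta$ be smooth, equal to $1$ on the unit ball and supported in the ball of radius $2$. Set
\[
Y=X-\sum_j\zeta\Big(\frac{X-\xi_j}R\Big)(X-\xi_j).
\]
Then $Y=\xi_j$ where $|X-\xi_j|\le R$, and $|V|\lesssim P$ outside these balls. Therefore
\[
|Y'|\lesssim P,\qquad|Y''|\lesssim P^{4/3}+\sum_j(|X-\xi_j|+R)^{-2}.
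\]
By \eqref{pass}, $Y$ has the required properties.

In both cases $\cG(X)\approx\cG(Y)$. So the function $\Gamma=\cG(X)+\sum_j\cG(\xi_j)$ satisfies
\begin{equation}\label{Gam}
\int_J\Gamma\,dt\lesssim P^{1/2}+|J|\,P\log P.
\end{equation}

\emph{Step 2.} We claim that every occupied characteristic satisfies $\int_{J'}|V|\,dt\lesssim R$ on every interval $J'\subset J$ with $|J'|\le P^{-3}$. This is clear if $r\ge R$ on $J'$. Otherwise $r\lesssim R$ on all of $J'$, because $|r'|\lesssim P$ where $r\ge R$. Relative to the nearby centre we then have $|x\cdot v|\lesssim1/P$ and
\[
(x\cdot v)'\ge|v|^2-\kappa_j\Phi_\varepsilon-C\ge\tfrac12|v|^2-CP^2.
\]
Thus $\int_{J'}|v|^2\,dt\lesssim1/P$. The claim follows from the Cauchy--Schwarz inequality.

\emph{Step 3.} By Step 2, all particles and centres move by $O(R)$ during such an interval $J'$. Writing $\cG$ as an integral over labels, we see that $\sup_{J'}\Gamma\lesssim\inf_{J'}\Gamma$. We split $J$ into intervals of length $P^{-3}$ and at most one shorter interval. This gives
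\[
\int_J(1+|V|)\Gamma\,dt\lesssim RP^3\int_J\Gamma\,dt+RP^{4/3}.
\]
The lemma follows from \eqref{dH}, \eqref{G} and \eqref{Gam}.
\end{proof}

We can now prove the principal estimate.

\begin{lemma}\label{L:growth}
As long as \eqref{sep} holds, $|\cH|\le\exp(Ce^{Ct})$ on all occupied characteristics.
\end{lemma}

\begin{proof}
Let $\cH_*(t)$ be the supremum of $|\cH|$ over occupied characteristics and times up to $t$. For fixed $\varepsilon$ it is finite and continuous. Choose a large $P_0$ with $\cH_*(0)<P_0^2$. Let $t_n$ be the first time at which $\cH_*=4^nP_0^2$.

Suppose that $t_n$ exists for some $n\ge1$, and put $P=2^nP_0$. Along some occupied characteristic, $|\cH|$ goes from $P^2/4$ to $P^2/2$ on an interval $J\subset[t_{n-1},t_n]$ without falling below $P^2/4$. Either $|J|>1$, or Lemma \ref{L:ext} gives
\[
P^2\lesssim P^{3/2}+|J|\,P^2\log P.
\]
For large $P_0$, in both cases $t_n-t_{n-1}\gtrsim1/\log P\gtrsim1/n$. Hence $t_n\ge c\log n$, which proves the lemma.
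\end{proof}

\begin{proof}[Proof of Theorem \ref{T:exist}]
Fix $T>0$ and $d\in(0,1]$ smaller than the initial distances between the centres. Let $T_\varepsilon$ be the largest time in $[0,T]$ up to which \eqref{sep} holds. The speeds of the centres are bounded while their distances exceed $d/2$. So there is $c>0$, independent of $\varepsilon$, such that $T_\varepsilon\ge c$ and the distances exceed $d/2$ on $[0,T_\varepsilon+c]$.

Along a subsequence $T_\varepsilon\to T_d>0$. On $[0,T_d]$, Lemma \ref{L:growth} with $d/2$ in place of $d$ gives uniform bounds on $\cH$ where $f^\varepsilon>0$, on $r^{1/2}\rho^\varepsilon$, on $E^\varepsilon$ and on $(\xi_j^\varepsilon)''$.

The measures $f^\varepsilon(t)$ are tight, because the kinetic energy and the mean displacement are bounded. By the equation they are equicontinuous in time as distributions. Along a further subsequence, $\xi^\varepsilon\to\xi$ in $C^1$ and $f^\varepsilon(t)\to f(t)$ narrowly, uniformly in $t$.

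By \eqref{ball}, sources within distance $s$ of any point contribute $O(s^{1/2})$ to the field there. Hence
\[
(K_\varepsilon*\rho^\varepsilon)(t,Y_\varepsilon)\to(K*\rho)(t,Y)\quad\text{whenever }Y_\varepsilon\to Y.
\]
Also $K_\varepsilon(\cdot-\xi_j^\varepsilon)\to K(\cdot-\xi_j)$ in $L^1_{\rm loc}$, while $f^\varepsilon$ is bounded. So the limit satisfies \eqref{V}--\eqref{N}.

Away from the centres $\cH$ converges locally uniformly, so its limit is bounded where $f(t)>0$. Near $\xi_j$ this limit is $h_j+O(1)$. Elsewhere it bounds $|V|^2$. Thus $(f,\xi)$ is a solution on $[0,T_d]$. By construction, either $T_d=T$ or two centres are at distance $d$ at time $T_d$.

Let $T_*$ be the supremum of all times of existence. By Theorem \ref{T:uniq}, any two solutions agree on their common interval. If $T_*<\infty$, take $T>T_*$. Then the second alternative occurs for every small $d$, which proves the continuation criterion.

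If $N=1$ or all $c_{jk}$ are negative, then by Lemma \ref{L:energy} one value of $d$ works for all times. Hence $T_*=\infty$, and the bound on $H(t)$ follows from Lemma \ref{L:growth}.
\end{proof}

\section{Appendix. Kepler variables}

We collect the facts about the equation
\begin{equation}\label{kep}
x'=v,\qquad v'=K(x)+F(t),\qquad|F|\le C_1,
\end{equation}
which were used in Section 3. Equation \eqref{rel} takes this form after $x,v,F$ are multiplied by $\kappa_j^{-1/3}$, which only changes constants. Put
\[
r=|x|,\quad h=\frac{|v|^2}2-\frac1r,\quad\ell=x\times v,\quad A=v\times\ell-\frac xr,\quad\sigma=x\cdot v,\quad u=(\ell,\sigma)\in\R^4.
\]
We assume $|h|\le H$ and $0<r\le r_0$, where $r_0$ is small in terms of $H$ and $C_1$. Constants depend only on $H$ and $C_1$.

Since $|u|^2=r^2|v|^2=2r+2hr^2$, we have
\[
r=\varrho(h,|u|^2)\approx|u|^2,\qquad\varrho(h,q)=\frac q{1+\sqrt{1+2hq}}.
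\]
Expanding the vector products gives
\[
A=\Big(|v|^2-\frac1r\Big)x-\sigma v,\qquad\ell\times A=(|\ell|^2-r)v+\frac\sigma rx,\qquad|A|^2=1+2h|\ell|^2.
\]
Solving for $x$ and $v$, we obtain
\begin{equation}\label{xv}
x=\frac{(|\ell|^2-r)A+\sigma\,\ell\times A}{1+2h|\ell|^2},\qquad
v=\frac{-\sigma A+(1+2hr)\,\ell\times A}{r\,(1+2h|\ell|^2)}.
\end{equation}
The pericentre time is defined by
\[
\tau=t-\Theta(h,u),\qquad\Theta(h,u)=\int_0^\sigma\frac{\varrho(h,|\ell|^2+s^2)}{1+2h\varrho(h,|\ell|^2+s^2)}\,ds.
\]

We regard $h,A,u$ as independent variables in the set $|h|\le H$, $|A|\le2$, $0<|u|\le u_0$. Here $u_0$ is small in terms of $H$, and $r_0$ is so small that the actual values satisfy $|u|\le u_0/2$. We say that $\Psi(h,A,u)$ has \emph{order $n$} if
\[
|\Psi|+|\partial_A\Psi|+|u|\,|\partial_u\Psi|+|u|^{-2}|\partial_h\Psi|\lesssim|u|^n.
\]
Orders add under multiplication. By \eqref{xv}, $x$ has order $2$ and $v$ has order $-1$. The function $\Theta$ is a convergent series $\sum_{k\ge0}h^kp_k(u)$, where $p_k$ is a homogeneous polynomial of degree $3+2k$. So $\Theta$, $\partial_u\Theta$ and $\partial_h\Theta$ have orders $3$, $2$ and $5$.

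Along a solution of \eqref{kep},
\[
h'=v\cdot F,\qquad\sigma'=\frac{1+2hr}r+x\cdot F,
\]
and
\begin{equation}\label{var}
\begin{gathered}
A'=F\times\ell+v\times(x\times F),\qquad\ell'=x\times F,\\
\tau'=-\partial_h\Theta\ v\cdot F-\partial_\ell\Theta\cdot(x\times F)-\partial_\sigma\Theta\ x\cdot F.
\end{gathered}
\end{equation}
The three right sides in \eqref{var} have the form $\Psi F$, with $\Psi$ of order $1$, $2$ and $4$ respectively.

\begin{lemma}\label{A:diff}
Consider two states at the same time, and put
\[
\Delta=|\delta\ell|+|\delta A|+r_+^{3/2}|\delta h|+|\delta\tau|/r_+.
\]
If $\Psi$ has order $n\ge1$, then $|\delta\Psi|\lesssim r_+^{(n-1)/2}\Delta$. Moreover $|\delta v|\lesssim\Delta/(r\tilde r)^{1/2}$.
\end{lemma}

\begin{proof}
Let $U=\max(|u|,|\tilde u|)\approx r_+^{1/2}$. By symmetry we may assume $|\ell|\ge|\tilde\ell|$. The integrand defining $\Theta$ is comparable to $|\ell|^2+s^2$. Hence
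\begin{align*}
U^2|\delta\sigma|&\lesssim|\Theta(h,\ell,\sigma)-\Theta(h,\ell,\tilde\sigma)|
\le|\delta\tau|+|\Theta(\tilde h,\tilde\ell,\tilde\sigma)-\Theta(h,\ell,\tilde\sigma)|\\
&\lesssim|\delta\tau|+U^2|\delta\ell|+U^5|\delta h|.
\end{align*}
So $|\delta u|\lesssim\Delta$. For $n\ge1$ the mean value theorem gives
\[
|\delta\Psi|\lesssim U^{n-1}\big(|\delta u|+U|\delta A|+U^3|\delta h|\big)\lesssim U^{n-1}\Delta.
\]
If $|\delta u|\le U/2$, the segment from $u$ to $\tilde u$ stays at distance at least $U/2$ from the origin. The same argument then applies to $v$, with $n=-1$. Otherwise
\[
|\delta v|\le|v|+|\tilde v|\lesssim\frac U{|u||\tilde u|}\lesssim\frac{|\delta u|}{|u||\tilde u|}.\qedhere
\]
\end{proof}

\begin{lemma}\label{A:time}
Let $x$ solve \eqref{kep} on a compact interval $J$, under the assumptions above. Then
\[
|\{t\in J:r(t)\le s\}|\lesssim s^{3/2}.
\]
If $t_0$ minimizes $r$ on $J$, then $|t-t_0|\lesssim r(t)^{3/2}$ for all $t\in J$. If $\Psi$ has order $n\ge1$, then
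\[
\sup_J|\Psi|+\int_J\Big|\frac{d\Psi}{dt}\Big|\,dt\lesssim\sup_Jr^{(n-1)/2}.
\]
\end{lemma}

\begin{proof}
For small $r_0$ we have $\sigma'\approx1/r$. In particular $(r^2)''=2\sigma'>0$, so $\{r\le s\}$ is an interval. On this interval $\sigma'\gtrsim1/s$ and $|\sigma|\lesssim s^{1/2}$, which bounds its length. Taking $s=r(t)$ gives the second claim.

Finally, $|u'|\lesssim1/r$, $|A'|\lesssim1$ and $|h'|\lesssim r^{-1/2}$. Hence $|d\Psi/dt|\lesssim r^{(n-1)/2}/r$, and $\int_Jr^{-1}\,dt\lesssim\int_J\sigma'\,dt\lesssim1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{LM} C. Lacave, E. Miot, Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex, \emph{SIAM J. Math. Anal.} 41 (2009), 1138--1163.
\end{thebibliography}

\end{document}
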